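\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bE}{\bar E}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{{\sc Sums of gradient flows and the Trotter product formula in arbitrary complete metric spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study functionals that generate gradient flows, in the sense of the evolution variational inequality, on a complete metric space. We prove that a proper sum of finitely many densely defined generators is again a generator, and that its flow is given by the Trotter product formula. No curvature bound, compactness, or compatibility between the functionals is assumed. We also prove the formula for constrained flows and for proximal maps, which need not be contractions. This extends the Hilbert space theorem of Kato and Masuda to the $2$-Wasserstein metric. The proof uses an idea of Carlen and Craig, the correction of the squared distance by the squared slope, which we apply to a relaxation of the sum. The last section treats diffusions with constraints and diffusions on metric measure spaces.
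\end{abstract}

\medskip
\centerline{Key Words: gradient flow, Trotter product formula, Moreau-Yosida regularization, Wasserstein metric.}

\section{Introduction}

Let $(X,d)$ be a complete metric space, and let $F:X\to\R\cup\{\infty\}$ be lower semicontinuous and \emph{proper}, meaning that $D(F):=\{F<\infty\}$ is not empty. For $\lambda\in\R$, we say that $F$ \emph{generates a $\lambda$-flow} if every $x\in\overline{D(F)}$ is the initial point of a continuous curve $t\mapsto S_tx$ satisfying the \emph{evolution variational inequality}
\begin{equation}\label{EVI}
\frac12d^2(S_tx,v)-\frac12d^2(S_{t'}x,v)+\int_{t'}^t\Big[F(S_rx)+\frac\lambda2d^2(S_rx,v)\Big]dr\le(t-t')F(v)
\end{equation}
for all $0\le t'\le t$ and $v\in D(F)$. Such a curve is unique, and the maps $S_t$ form a semigroup. With $\tau_\lambda:=\int_0^\tau e^{\lambda r}dr$, they satisfy
\begin{gather}
d(S_\tau x,S_\tau y)\le e^{-\lambda\tau}d(x,y),\label{contraction}\\
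\frac{1+\lambda\tau_\lambda}{2}d^2(S_\tau x,v)-\frac12d^2(x,v)\le\tau_\lambda\,[F(v)-F(S_\tau x)].\label{flowineq}
\end{gather}
Conversely, a semigroup with continuous orbits that satisfies (\ref{flowineq}) is the $\lambda$-flow of $F$. For these facts, see \cite[Section 3]{MS}.

Now suppose that $E_1,\dots,E_m$ generate flows $S^1,\dots,S^m$, and that $E:=E_1+\dots+E_m$ is proper. Two questions arise. Does $E$ generate a flow $S$? If so, is it given by the \emph{Trotter product formula}
\begin{equation}\label{trotter}
S_tz=\lim_{n\to\infty}\big(S^m_{t/n}\circ\dots\circ S^1_{t/n}\big)^nz\ ?
\end{equation}

In a Hilbert space, the generators are the $\lambda$-convex functionals, so the first question is trivial. The second was answered by Kato \cite{K} for nonnegative quadratic forms, and by Kato and Masuda \cite{KM} for convex functionals. Their theorem requires no relation between the $E_i$ beyond $D(E)\ne\emptyset$, and it allows proximal maps in place of the flows. Stojkovic \cite{St} extended it to CAT(0) spaces using ultrapowers, and Ba\v c\'ak \cite{B} gave another proof using weak convergence. Both arguments depend on nonpositive curvature.

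Much less is known in other spaces, the $2$-Wasserstein space being the main example. Cl\'ement and Maas \cite{CM} proved a product formula for two proximal maps in the framework of Ambrosio, Gigli, and Savar\'e \cite{AGS}. Ohta and P\'alfia \cite{OP} proved one in CAT(1) spaces, under a compactness assumption. Both results need a compatibility condition: the total increase of one functional during the steps taken for the other must stay bounded as the step size tends to zero. This fails already for a diffusion split from a constraint, where each step makes the other functional infinite (see Section \ref{constraints}). To our knowledge, it has remained open whether the theorem of Kato and Masuda holds without such a condition in these spaces. In a general metric space, where convexity does not guarantee the existence of a flow, the first question appears to have been open as well.

Our first result answers both questions, with no assumption on the geometry of $X$.

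\begin{thm}[Sums of gradient flows]\label{sumthm}
Let $(X,d)$ be a complete metric space. For $1\le i\le m$, let $E_i$ have dense domain and generate a $\lambda_i$-flow $S^i$. If $E=\sum_iE_i$ is proper, then it generates a $\lambda$-flow $S$, with $\lambda=\sum_i\lambda_i$. For every $z\in\overline{D(E)}$, formula (\ref{trotter}) holds, uniformly for $t$ in bounded intervals.
\end{thm}

In applications, some of the $E_i$ encode constraints, and some of the flows are replaced by proximal maps. We therefore allow two kinds of factors in the product.

\begin{defi}[Factors]\label{factordef}
Let $F$ be proper and lower semicontinuous, and let $T_\tau:X\to D(F)$ be defined for all sufficiently small $\tau>0$.
\begin{itemize}
\item $T$ is a \emph{proximal factor} for $(F,\lambda)$ if there is $\gamma>0$ such that, for all $x\in X$ and $v\in D(F)$,
\begin{equation}\label{proxineq}
\frac{1+\lambda\tau}{2}d^2(T_\tau x,v)-\frac12d^2(x,v)+\frac\gamma2d^2(x,T_\tau x)\le\tau\,[F(v)-F(T_\tau x)].
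\end{equation}
\item $T$ is a \emph{flow factor} for $(F,\lambda)$ if $F$ generates a $\lambda$-flow $S$ and $T_\tau=S_\tau\circ P$, where $P$ is a $1$-Lipschitz retraction of $X$ onto $\overline{D(F)}$ such that
\begin{equation}\label{strict}
d(Px,v)<d(x,v)\qquad\text{for }x\notin\overline{D(F)},\ v\in\overline{D(F)}.
\end{equation}
\end{itemize}
\end{defi}

With $\gamma=1$, (\ref{proxineq}) is the variational inequality for the proximal map in \cite[Theorem 4.1.2]{AGS}. If $D(F)$ is dense, the flow itself is a flow factor.

\begin{thm}[Product formula]\label{prodthm}
Let $(X,d)$ be a complete metric space, let $T^i$ be a factor for $(E_i,\lambda_i)$ for $1\le i\le m$, and assume that $E=\sum_iE_i$ is proper. If factors of both kinds occur, assume also that the proximal ones are $e^{C\tau}$-Lipschitz for some $C$. Then $E$ generates a $\lambda$-flow $S$, with $\lambda=\sum_i\lambda_i$, and for all $z\in\overline{D(E)}$ and $t_*>0$,
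\begin{equation}\label{prodconv}
\lim_{\sigma\to0}\ \sup_{0\le t\le t_*}d\Big(\big(T^m_\sigma\circ\dots\circ T^1_\sigma\big)^{\lfloor t/\sigma\rfloor}z\,,\,S_tz\Big)=0.
\end{equation}
\end{thm}

When all factors are proximal, no continuity of the maps $T^i_\tau$ is required. In Section \ref{sharp}, we show that (\ref{strict}) cannot be dropped, even for $X=\R$.

\begin{cl}[The Kato-Masuda theorem in the $2$-Wasserstein metric]\label{wasscor}
Let $H$ be a separable Hilbert space. For $1\le i\le m$, let $E_i:\cP_2(H)\to\R\cup\{\infty\}$ be coercive, lower semicontinuous, and $\lambda_i$-convex along generalized geodesics with arbitrary base point, and let $J^i_\tau$ be its proximal map. If $E=\sum_iE_i$ is proper, then for every $\mu\in\overline{D(E)}$,
\[
\lim_{n\to\infty}W_2\Big(\big(J^m_{t/n}\circ\dots\circ J^1_{t/n}\big)^n\mu\,,\,S_t\mu\Big)=0,
\]
uniformly for $t$ in bounded intervals, where $S$ is the flow of $E$.
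\end{cl}

Let us explain the difficulty. The product evaluates each $E_i$ at a different point, and $E$ may be infinite at all of them. A trajectory with a very small step size can still serve as the test point $v$ for a trajectory with a larger one. The reverse is not true, so the usual proof of the Cauchy property, which adds two such inequalities, breaks down. Nor is it enough to identify $E$ as a variational limit, since $\Gamma$-convergence of generators does not imply convergence of their flows \cite[Section 4.4]{MS2}.

We instead compare all trajectories with one sequence $b_1,b_2,\dots$ of proximal points for a relaxation of $E$, taken with time steps at most $h$. These points are admissible test points for every small step size. We have no exact variational inequality for them, however, and this is where the idea of Carlen and Craig \cite{CC} enters. They showed that the proximal map of a convex functional $F$ in the $2$-Wasserstein metric does not increase
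\[
W_2^2(\mu,\nu)+\frac{\tau^2}2|\partial F|^2(\mu)+\frac{\tau^2}2|\partial F|^2(\nu),
\]
where $|\partial F|$ is the metric slope. Any growth of the squared distance in one step is paid for by the decrease of the squared slope. We find that the defect in our variational inequality is paid for in the same way. If $s_k$ is a suitable bound for the slope at $b_k$, and $u_\sigma$ is the product in (\ref{prodconv}), then
\begin{equation}\label{Lambda}
\Lambda_k:=\frac12d^2(u_\sigma(t_k),b_k)+C_0h\,(1+s_k^2)
\end{equation}
satisfies $\Lambda_{k+1}\le e^{C(t_{k+1}-t_k)}\Lambda_k+o(1)$ as $\sigma\to0$. Since $\Lambda_1$ can be made arbitrarily small, the trajectories $u_\sigma$ are Cauchy.

\begin{remark}
Several other ingredients have precedents. Our bound on the distance from a proximal point to a trajectory is modeled on the error analysis of Muratori and Savar\'e \cite{MS}, where the flow is assumed to exist. Differentiating the Moreau-Yosida regularization in the time step is De Giorgi's device \cite[Chapter 3]{AGS}. The interpolation of squared distances comes from \cite{NSV} and \cite[Chapter 4]{AGS}. Ultrapowers were used for product formulas in \cite{St}, although we have no projection from the ultrapower back to $X$, and do not need one. Our argument gives no rate of convergence.
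\end{remark}

Because $X$ need not contain any geodesics, we cannot use convexity to show that the slope decreases along proximal steps. We arrange this, up to a controlled error, by choosing each time step with the following lemma.

\begin{lm}[Choice of the time step]\label{steplem}
Let $h,\alpha>0$ and $s\ge0$. Let $N:(0,h]\to[0,\infty)$ be nondecreasing, with $2N(h)\le h(s^2+\alpha h/4)$. Then $N$ is differentiable at some $r\in(0,h)$ for which $\Delta:=s^2+\alpha r-2N'(r)$ satisfies
\[
\Delta\ge\alpha h/8\qquad\text{and}\qquad 2N(r)\ge r(s^2-2\Delta).
\]
\end{lm}

\begin{proof}
By monotonicity, $N'$ exists almost everywhere and $\int_0^rN'\le N(r)$. Let $\beta\ge-\alpha h$ be the essential infimum of $2N'(r)-\alpha r$ on $(0,h)$. Comparison with the mean value gives $\beta\le s^2-\alpha h/4$. Choose $r$ with $2N'(r)-\alpha r<\beta+\alpha h/8$, that is, $s^2-\Delta<\beta+\alpha h/8$. Then $\Delta>\alpha h/8$, and hence $\beta>s^2-2\Delta$. Finally, $2N(r)\ge\int_0^r2N'\ge r\beta$.
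\end{proof}

\section{The Relaxed Energy and its Proximal Points}

\subsection{Estimates for a Single Factor}

Assume the hypotheses of Theorem \ref{prodthm}. Fix $o\in D(E)$ and write $\jb x:=(1+d^2(x,o))^{1/2}$. Let $\gamma_i$ be the constant in (\ref{proxineq}) if $T^i$ is proximal, and let $\gamma_i=0$ otherwise.

There are $\ell>0$ and $0<\tau_0\le1/2$ such that the following holds. For $\tau\le\tau_0$, $x\in X$, $x'=T^i_\tau x$, and $v\in D(E_i)$,
\begin{equation}\label{crude}
\frac12d^2(x',v)-\frac12d^2(x,v)+\frac{\gamma_i}2d^2(x,x')\le\tau[E_i(v)-E_i(x')]+\ell\tau\big[d^2(x,v)+d^2(x',v)\big].
\end{equation}
For a proximal factor this is immediate. For a flow factor, apply (\ref{flowineq}) at $Px$, use $d(Px,v)\le d(x,v)$, and multiply by $\tau/\tau_{\lambda_i}=1+O(\tau)$.

Fixing $x$ and $\tau$ in (\ref{crude}) gives a quadratic lower bound for $E_i$. Taking $v=o$ then bounds $\jb{x'}$. Thus, after increasing $\ell$ and decreasing $\tau_0$,
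\begin{equation}\label{growth}
E_i(x)\ge-\ell\jb x^2\qquad\text{and}\qquad\jb{T^i_\tau x}\le e^{\ell\tau}\jb x.
\end{equation}
Consequently, if $\jb x$, $\jb v$, and $E_i(v)$ are at most $R$, there is a constant $C_R$ such that
\begin{equation}\label{fejer}
d^2(x',v)+\gamma_id^2(x,x')\le d^2(x,v)+C_R\tau\qquad\text{and}\qquad\tau E_i(x')\le C_R.
\end{equation}

\subsection{Cycles and the Relaxed Energy}

For $0<\sigma\le\tau_0$ and $x\in X$, set $x_0=x$ and $x_i=T^i_\sigma x_{i-1}$, and define
\[
Q_\sigma x:=x_m,\qquad e_\sigma(x):=\sum_{i=1}^mE_i(x_i),\qquad w_\sigma(x):=\Big(\sum_{T^i\text{ proximal}}d^2(x_{i-1},x_i)\Big)^{1/2}.
\]
We want to relax $E$ so that the points $x_1,\dots,x_m$ become competitors. We have no a priori reason for them to be close together, because a flow may move a point a long way in a short time. We therefore ask only that they nearly close up.

For $0<\ep\le\tau_0$, an \emph{$\ep$-cycle at $v$} is a sequence $v=v_0,v_1,\dots,v_m$ such that $d(v_m,v)<\ep$ and, for each $i\ge1$, one of the following holds:
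\begin{itemize}
\item[(a)] $d(v_{i-1},v_i)<\ep$;
\item[(b)] $T^i$ is a flow factor, and $v_i=T^i_\delta v_{i-1}$ for some $0<\delta<\ep$.
\end{itemize}
The \emph{relaxed energies} are
\[
E^\ep(v):=\inf\Big\{\sum_{i=1}^mE_i(v_i):(v_i)\text{ is an $\ep$-cycle at }v\Big\},\qquad\bE(v):=\sup_{\ep}E^\ep(v).
\]
The constant cycle shows that $\bE\le E$.

\begin{lm}[Properties of one cycle]\label{cyclelem}
There are $L\ge1$ and $\gamma>0$ such that, for $0<\sigma,\ep\le\tau_0$, the following hold.
\begin{itemize}
\item[(S1)] $E^\ep$ increases to $\bE$ as $\ep\downarrow0$, and $\bE(o)<\infty$. Both $E^\ep(x)$ and $e_\sigma(x)$ are at least $-L\jb x^2$, and $\jb{Q_\sigma x}\le e^{L\sigma}\jb x$.
\item[(S2)] $e_\sigma(x)\ge E^\ep(x)$ whenever $\sigma+w_\sigma(x)+d(x,Q_\sigma x)<\ep$.
\item[(S3)] For each $R$ there is $C_R$ such that, if $\jb x$, $\jb v$, and $E^{\sigma^3}(v)$ are at most $R$, then
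\[
\frac12d^2(Q_\sigma x,v)-\frac12d^2(x,v)+\frac\gamma2w_\sigma^2(x)\le\sigma\big[E^{\sigma^3}(v)-e_\sigma(x)+Ld^2(x,v)\big]+C_R\sigma^2.
\]
\item[(S4)] Either $d(x,Q_\sigma x)\le Lw_\sigma(x)$ for all $x$ and $\sigma$, or $Q_\sigma$ is $e^{L\sigma}$-Lipschitz for all $\sigma$.
\end{itemize}
\end{lm}

\begin{proof}
By (\ref{growth}), the points of an $\ep$-cycle at $v$ satisfy $\jb{v_i}\le C\jb v$, and (S1) follows. Under the hypothesis of (S2), the points $x_0,\dots,x_m$ form an $\ep$-cycle at $x$. The first alternative in (S4) holds if all factors are proximal. Otherwise the second holds, by (\ref{contraction}) and the Lipschitz assumption in Theorem \ref{prodthm}.

For (S3), take a $\sigma^3$-cycle at $v$ with $\sum_iE_i(v_i)\le R+1$. Below, $C$ may depend on $R$. All the points involved lie in a fixed ball, and $|E_i(v_i)|\le C$ by (\ref{growth}). We claim that, for each $i$,
\begin{multline}\label{link}
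\frac12d^2(x_i,v_i)-\frac12d^2(x_{i-1},v_{i-1})+\frac{\gamma_i}2d^2(x_{i-1},x_i)\\
\le\sigma[E_i(v_i)-E_i(x_i)]+2\ell\sigma\,d^2(x_{i-1},v_{i-1})+C\sigma^2.
\end{multline}
In case (a), apply (\ref{crude}) and (\ref{fejer}) with the test point $v_i$, and use $d(x_{i-1},v_i)\le d(x_{i-1},v_{i-1})+\sigma^3$.

In case (b), set $x^*:=T^i_\delta x_{i-1}$. Then $x_i=T^i_{\sigma-\delta}x^*$, and by (\ref{contraction}),
\[
d(x^*,v_i)\le d(x_{i-1},v_{i-1})+C\sigma^3.
\]
Applying (\ref{crude}) and (\ref{fejer}) to $x^*$, with $\tau=\sigma-\delta\ge\sigma/2$, gives (\ref{link}) with $\sigma-\delta$ in place of $\sigma$ in front of the bracket. By (\ref{fejer}), $E_i(x_i)\le C/\sigma$, so the difference $\delta[E_i(x_i)-E_i(v_i)]$ is at most $C\sigma^2$. This proves the claim.

By induction, (\ref{link}) gives $d^2(x_i,v_i)\le d^2(x,v)+C\sigma$. Now sum (\ref{link}) over $i$, use $d(v_m,v)<\sigma^3$, and take the infimum over cycles. This yields (S3) for any $L\ge2m\ell$.
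\end{proof}

\subsection{Schemes and Their Enlargements}

By a \emph{scheme} we mean a pseudometric space $(Y,d)$ with a base point $o$, together with maps $Q_\sigma:Y\to Y$ and functions $e_\sigma:Y\to\R$, $w_\sigma:Y\to[0,\infty)$, and $E^\ep:Y\to\R\cup\{\infty\}$ satisfying (S1)--(S4). Note that (S3) remains true if $E^{\sigma^3}(v)$ is replaced by the larger number $\bE(v)$, provided $\bE(v)\le R$. Taking $v=o$, we see that $e_\sigma$ and $w_\sigma$ are bounded on bounded sets for each $\sigma$.

We need lower bounds that hold before the limit $\ep\to0$ is taken. If $G:Y\to\R$ is bounded on bounded sets, we write
\[
\bE\succeq G
\]
to mean that for every bounded set $B$ and every $\eta>0$, there is $\ep>0$ such that $E^\ep\ge G-\eta$ on $B$. This implies $\bE\ge G$. Similarly, for $\bE(x)<\infty$ and $0<r\le1/(8L)$, we define the \emph{relaxed Moreau-Yosida regularization}
\[
M_r(x):=\sup_\ep\ \inf_{v\in Y}\Big\{E^\ep(v)+\frac1{2r}d^2(x,v)\Big\}.
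\]
By (S1), the expression in braces is at least $2Ld^2(x,v)-2L\jb x^2$. So $M_r(x)$ is finite, it is at most $\bE(x)$, and it is nonincreasing in $r$.

There need not be a point of $Y$ at which this value is attained, so we enlarge the space. Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$, and let $\widehat Y$ be the set of bounded sequences in $Y$. For $x=(x_n)$ and $y=(y_n)$, put
\[
d(x,y):=\lim_\cU d(x_n,y_n),\qquad Q_\sigma x:=(Q_\sigma x_n),\qquad E^\ep(x):=\lim_\cU E^\ep(x_n),
\]
and define $e_\sigma$ and $w_\sigma$ by ultralimits in the same way. As before, $\bE:=\sup_\ep E^\ep$. Each of (S1)--(S4) passes to the limit, with $C_{R+1}$ in place of $C_R$. Thus $\widehat Y$ is a scheme with the same $L$, and we call it the \emph{enlargement} of $Y$.

We identify $Y$ with the constant sequences, on which all the data are unchanged. For $x\in Y$, the value $M_r(x)$ is also unchanged, since each infimum in its definition is. If $G$ is a polynomial in the distances to finitely many points of $Y$, then a relation $\bE\succeq G$ in $Y$ persists in $\widehat Y$. We may therefore enlarge finitely many times without losing what has been established.

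\begin{lm}[Relaxed proximal points]\label{proxlem}
Let $\bE(x)<\infty$ and $0<r\le1/(8L)$. There is $y\in\widehat Y$ such that
\begin{equation}\label{attained}
\bE(y)+\frac1{2r}d^2(x,y)=M_r(x).
\end{equation}
In particular, $\bE(y)\le\bE(x)$. Moreover, with $a:=d(x,y)/r$, we have in $\widehat Y$
\begin{equation}\label{roughslope}
\bE\succeq\bE(y)-a\,d(y,\cdot)-\frac1{2r}d^2(y,\cdot).
\end{equation}
\end{lm}

\begin{proof}
Take $\ep_n\to0$, and choose $y_n$ with $E^{\ep_n}(y_n)+d^2(x,y_n)/(2r)\le M_r(x)+1/n$. The sequence $y=(y_n)$ is bounded. For each $\ep$, we have $E^\ep(y_n)\le E^{\ep_n}(y_n)$ for large $n$, which gives ``$\le$'' in (\ref{attained}). The opposite inequality holds by the definition of $M_r(x)$. The same definition gives $\bE\succeq M_r(x)-d^2(x,\cdot)/(2r)$. Inserting (\ref{attained}) and $d(x,\cdot)\le ra+d(y,\cdot)$ yields (\ref{roughslope}).
\end{proof}

\section{Proofs of Theorems \ref{sumthm} and \ref{prodthm} and Corollary \ref{wasscor}}

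We first work in an arbitrary scheme. The \emph{trajectory from $z$} is $u_\sigma(t):=Q_\sigma^{\lfloor t/\sigma\rfloor}z$. We write $o(1)$ for a quantity that tends to zero as $\sigma\to0$.

An estimate is \emph{locally uniform in $v$} if, for each $R$, its $o(1)$ term is uniform over all $v$ with $\jb v\le R$ and $E^{\sigma^3}(v)\le R$. If $E^{\sigma^3}(v)\ge G(v)-o(1)$ locally uniformly in $v$, then $\bE\succeq G$. Indeed, given a bounded set, we may take $R$ larger than the supremum of $G$ on it, and then the points with $E^{\sigma^3}(v)>R$ cause no trouble.

\begin{lm}[Variational inequality for trajectories]\label{trajlem}
Let $z$ lie in the closure of $\{\bE<\infty\}$, let $\bE\succeq G$, and fix $t_*>0$. Then the trajectory from $z$ satisfies
\begin{equation}\label{traj}
\frac12d^2(u_\sigma(t),v)-\frac12d^2(u_\sigma(t'),v)\le\int_{t'}^t\Big[E^{\sigma^3}(v)-G(u_\sigma)+Ld^2(u_\sigma,v)\Big]+o(1),
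\end{equation}
uniformly for $0\le t'\le t\le t_*$ and locally uniformly in $v$.
\end{lm}

\begin{proof}
Write $z_k=Q_\sigma^kz$ for $k\sigma\le t_*+1$. By (S1), these points lie in a ball $B$ that does not depend on $\sigma$. Given $\eta>0$, choose $\ep$ with $E^\ep\ge G-\eta$ on $B$, and let $\sigma<\ep/3$. Call $k$ \emph{exceptional} if $w_\sigma(z_k)\ge\ep/3$ or $d(z_k,z_{k+1})\ge\ep/3$.

The number of exceptional indices stays bounded as $\sigma\to0$. To see this, sum (S3) with $v=o$ to get $\sum_kw_\sigma^2(z_k)\le C$. Under the first alternative in (S4), this suffices. Under the second, $d(z_k,z_{k+1})\le C\,d(z,Q_\sigma z)$. If $\bE(v)<\infty$, then (S3) with $x=v$ shows that $Q_\sigma v\to v$. Such points approximate $z$, and the maps $Q_\sigma$ are uniformly Lipschitz, so $d(z,Q_\sigma z)\to0$ as well. This proves the assertion.

By (S2), $e_\sigma(z_k)\ge G(z_k)-\eta$ unless $k$ is exceptional. By (S1), $e_\sigma(z_k)\ge G(z_k)-C$ in every case. Summing (S3) over $\lfloor t'/\sigma\rfloor\le k<\lfloor t/\sigma\rfloor$ now gives (\ref{traj}) with an error at most $\eta t_*+O(\sigma)$. Here we used that the integrand is bounded in order to adjust the endpoints. Since $\eta$ is arbitrary, the lemma follows.
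\end{proof}

Next, we use these trajectories to improve (\ref{roughslope}) to an ``above the tangent line'' inequality whose quadratic term does not depend on $r$. We say that $s\ge0$ is a \emph{slope bound} at $x$ if $\bE(x)<\infty$ and
\[
\bE\succeq\bE(x)-s\,d(x,\cdot)-2Ld^2(x,\cdot).
\]

\begin{lm}[Short time estimate]\label{shortlem}
Suppose that $\bE(x)<\infty$ and $\bE\succeq\bE(x)-s\,d(x,\cdot)-\kappa d^2(x,\cdot)$, where $s\ge0$ and $\kappa\ge L$. Then $s$ is a slope bound at $x$. Moreover, for $0<t\le1/\kappa$, the trajectory from $x$ satisfies
\begin{equation}\label{short}
\frac12d^2(u_\sigma(t),v)-\frac12d^2(x,v)\le t\big[E^{\sigma^3}(v)-\bE(x)\big]+\frac{t^2s^2}2(1+c\kappa t)+2Lt\,d^2(x,v)+o(1),
\end{equation}
locally uniformly in $v$, where $c$ is an absolute constant.
\end{lm}

\begin{proof}
Apply Lemma \ref{trajlem} with $G$ equal to the given lower bound, and put $\rho(t):=d(u_\sigma(t),x)$. Taking $v=x$, we find that for any $\eta>0$ and all small $\sigma$,
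\[
\rho^2(t)\le\psi^2(t):=\eta^2+2\int_0^t(s\rho+2\kappa\rho^2).
\]
Then $\psi'\le s+2\kappa\psi$, so $\rho(t)\le(\eta+st)e^{2\kappa t}$. Hence
\begin{equation}\label{speed}
\rho(t)\le st(1+7\kappa t)+o(1),\qquad\text{uniformly for }t\le1/\kappa.
\end{equation}
For general $v$, the integrand in (\ref{traj}) is at most
\[
E^{\sigma^3}(v)-\bE(x)+s\rho+3\kappa\rho^2+2Ld^2(x,v).
\]
Inserting (\ref{speed}) and integrating gives (\ref{short}).

By the triangle inequality, the left side of (\ref{short}) is at least $-\rho(t)\,d(x,v)$. Dividing by $t$ and using (\ref{speed}), we obtain
\[
\bE\succeq\bE(x)-s(1+7\kappa t)\,d(x,\cdot)-2Ld^2(x,\cdot)-\frac{ts^2}2(1+c\kappa t).
\]
As $t\to0$, the right side converges uniformly on bounded sets, so $s$ is a slope bound.
\end{proof}

In particular, the number $a$ in Lemma \ref{proxlem} is a slope bound at $y$. We now prove a variational inequality for one proximal step, in which the defect is measured by the decrease of the squared slope.

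\begin{lm}[Corrected variational inequality]\label{keylem}
Let $0<h\le1/(16L)$, and let $s$ be a slope bound at $x$. Put $q:=1+s^2$ and $K:=32L$. There are $r\in(0,h)$ and $y\in\widehat Y$ such that $\bE(y)\le\bE(x)$, the number $a:=d(x,y)/r$ is a slope bound at $y$, and
\begin{gather}
\Delta:=s^2-a^2+Kqr\ \ge\ Kqh/8,\label{drop}\\
\bE\succeq\bE(x)+\frac{d^2(y,\cdot)-d^2(x,\cdot)}{2r}-C\big[d^2(y,\cdot)+\Delta\big].\label{key}
\end{gather}
The constant $C$ depends only on $L$.
\end{lm}

\begin{proof}
The function $N(r):=\bE(x)-M_r(x)$ is nonnegative and nondecreasing. By (\ref{attained}) with $r=h$ and the slope bound at $x$,
\[
N(h)\le\max_{\rho\ge0}\Big(s\rho+2L\rho^2-\frac{\rho^2}{2h}\Big)=\frac{hs^2}{2(1-4Lh)}\le\frac h2\Big(s^2+\frac{Kqh}4\Big).
\]
Choose $r$ by Lemma \ref{steplem}, with $\alpha=Kq$, and then choose $y$ by Lemma \ref{proxlem}. For $r'$ near $r$,
\[
N(r')\ge\bE(x)-\bE(y)-\frac1{2r'}d^2(x,y),
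\]
with equality at $r'=r$. Since $N$ is differentiable at $r$, this forces $2N'(r)=a^2$. Lemma \ref{steplem} therefore gives (\ref{drop}), together with
\begin{equation}\label{Nlower}
2N(r)\ge r(s^2-2\Delta).
\end{equation}
Since $Kh\le2$, we have $a^2\le3q$. Also $\Delta\ge4qh$, so
\begin{equation}\label{absorb}
rs^2\le\Delta\qquad\text{and}\qquad ra^2\le\Delta.
\end{equation}

Let $p_\sigma$ be the position at time $r$ of the trajectory from $x$. Apply (\ref{short}) in $\widehat Y$, with $t=r$ and $\kappa=2L$. Taking $v=y$, and using $N(r)=\bE(x)-\bE(y)-ra^2/2$, (\ref{absorb}), and (\ref{Nlower}), we find
\[
\frac12d^2(p_\sigma,y)\le-rN(r)+\frac{r^2s^2}2+Cr^2\Delta+o(1)\le Cr^2\Delta+o(1).
\]
For general $v$, the triangle inequality and Young's inequality then give
\[
\frac12d^2(p_\sigma,v)\ge\frac12d^2(y,v)-d(y,v)\,d(p_\sigma,y)\ge\frac{1-r}2d^2(y,v)-Cr\Delta-o(1).
\]
Insert this in (\ref{short}) and divide by $r$. The result is
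\[
E^{\sigma^3}(v)\ge\bE(x)+\frac{d^2(y,v)-d^2(x,v)}{2r}-\frac12d^2(y,v)-2Ld^2(x,v)-C\Delta-o(1),
\]
locally uniformly in $v$. Since $d^2(x,v)\le2d^2(y,v)+2\Delta$ by (\ref{absorb}), this proves (\ref{key}).
\end{proof}

We can now show that the corrected distance (\ref{Lambda}) controls the trajectories.

\begin{prop}[Cauchy property]\label{cauchy}
Let $Y$ be a scheme, let $z$ lie in the closure of $\{\bE<\infty\}$, and fix $t_*>0$. As $\sigma\to0$, the trajectories from $z$ are uniformly Cauchy on $[0,t_*]$. If $Y$ is a complete metric space, their limit is continuous.
\end{prop}

\begin{proof}
Fix $b_0\in Y$ with $\bE(b_0)<\infty$, and fix $0<h\le1/(16L)$. Let $b_1$ be given by Lemma \ref{proxlem}, with $x=b_0$ and $r=h$. Then $s_1:=d(b_0,b_1)/h$ is a slope bound at $b_1$. Using $b_1$ as a competitor for $M_{2h}(b_0)$ shows that
\begin{equation}\label{first}
hs_1^2\le4\,[M_h(b_0)-M_{2h}(b_0)].
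\end{equation}
The right side tends to zero with $h$, because $M_h(b_0)$ is monotone in $h$ and at most $\bE(b_0)$.

Apply Lemma \ref{keylem} repeatedly, enlarging the scheme each time. This produces points $b_k$, slope bounds $s_k$, steps $r_k<h$ from $b_k$ to $b_{k+1}$, and defects $\Delta_k$. Put $q_k:=1+s_k^2$, $t_1:=0$, and $t_{k+1}:=t_k+r_k$. By (\ref{drop}),
\begin{equation}\label{budget}
q_{k+1}+\Delta_k=(1+Kr_k)\,q_k,\qquad\Delta_k\ge Kq_kh/8.
\end{equation}
It follows that $1\le q_{k+1}\le q_1\exp(Kt_{k+1}-kKh/8)$. Thus $t_{k+1}>t_*$ after finitely many steps, and we stop there. We work in the last enlargement, where the trajectories from $z$ are the same as in $Y$.

Fix $k$. For $t\in[t_k,t_{k+1}]$ and $j=0,1$, define
\[
\theta(t):=\frac{t-t_k}{r_k},\qquad f_j(t):=\frac12d^2(u_\sigma(t),b_{k+j}),\qquad\Phi:=(1-\theta)f_0+\theta f_1.
\]
The definitions of $\Phi$ on adjacent intervals agree at their common endpoint. Apply Lemma \ref{trajlem} with $v=b_{k+j}$, taking for $G$ the right side of (\ref{key}) for the step from $b_k$ to $b_{k+1}$. Since $\bE(b_{k+j})\le\bE(b_k)$, we obtain, uniformly for $t_k\le t'\le t\le t_{k+1}$,
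\begin{equation}\label{two}
f_j(t)-f_j(t')\le\int_{t'}^tg_j+o(1),\qquad g_j:=\frac{f_0-f_1}{r_k}+C(2f_1+\Delta_k)+2Lf_j.
\end{equation}

For $j=1$, integrate the inequality on $[t',t]$ against $dt'/r_k$, over $t'\in[t_k,t]$. For $j=0$, integrate the inequality on $[t_k,t']$ in the same way, and add $1-\theta(t)$ times the inequality on $[t_k,t]$. This gives
\begin{align*}
\theta(t)f_1(t)-\frac1{r_k}\int_{t_k}^tf_1&\le\int_{t_k}^t\theta g_1+o(1),\\
(1-\theta(t))f_0(t)-f_0(t_k)+\frac1{r_k}\int_{t_k}^tf_0&\le\int_{t_k}^t(1-\theta)g_0+o(1).
\end{align*}
When we add these, all terms containing $1/r_k$ cancel. By the triangle inequality and (\ref{absorb}),
\begin{equation}\label{fPhi}
f_j\le2\Phi+d^2(b_k,b_{k+1})\le2\Phi+h\Delta_k.
\end{equation}
Hence, for a constant $C_0$ depending only on $L$,
\[
\Phi(t)\le\Phi(t_k)+C_0h\Delta_k+C_0\int_{t_k}^t\Phi+o(1).
\]
Define $\Lambda_k:=\Phi(t_k)+C_0hq_k$, which is (\ref{Lambda}). Gronwall's inequality and (\ref{budget}) give
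\[
\Phi(t)+C_0hq_{k+1}\le e^{C_0r_k}\big[\Phi(t_k)+C_0h(\Delta_k+q_{k+1})\big]+o(1)\le e^{(C_0+K)r_k}\Lambda_k+o(1).
\]
In particular, $\Lambda_{k+1}\le e^{(C_0+K)r_k}\Lambda_k+o(1)$.

Let $b(t):=b_k$ for $t\in[t_k,t_{k+1})$. The number of steps does not depend on $\sigma$. Iterating the last estimate, and using (\ref{fPhi}) and $\Delta_k\le3q_k\le Cq_1$, we conclude that
\[
\limsup_{\sigma\to0}\ \sup_{t\le t_*}d^2(u_\sigma(t),b(t))+\max_kd^2(b_k,b_{k+1})\le C\big[d^2(z,b_0)+h+hs_1^2\big],
\]
where $C$ depends only on $L$ and $t_*$. By (\ref{first}), we can make the right side less than any given $\delta^2$, by first taking $b_0$ close to $z$ and then taking $h$ small. Thus any two trajectories with small enough step sizes are within $2\delta$ of each other on $[0,t_*]$. If they have a limit $u$, then $d(u(t),u(t'))\le3\delta$ whenever $|t-t'|\le\min_kr_k$, so $u$ is continuous.
\end{proof}

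It remains to identify the limit. For this we return to $X$ and the original functionals.

\begin{proof}[Proof of Theorem \ref{prodthm}]
Let $z\in\overline{D(E)}$. By Lemma \ref{cyclelem}, $X$ is a scheme, and $\bE\le E$. By Proposition \ref{cauchy}, $u_\sigma$ converges, uniformly on bounded intervals, to a continuous curve $u$ with $u(0)=z$. We must show that $u$ satisfies (\ref{EVI}) for $E$.

Put $u^0_\sigma(t):=u_\sigma(t)$ and $u^i_\sigma(t):=T^i_\sigma u^{i-1}_\sigma(t)$. We claim that $u^i_\sigma(t)\to u(t)$ for all $i$ and $t$. This holds for $i=0$ and for $i=m$, because $u^m_\sigma(t)=u_\sigma(t+\sigma)$. By (\ref{fejer}),
\[
d^2(u^i_\sigma(t),o)+\gamma_id^2(u^{i-1}_\sigma(t),u^i_\sigma(t))\le d^2(u^{i-1}_\sigma(t),o)+C\sigma.
\]
Therefore $d(u^i_\sigma(t),o)\to d(u(t),o)$ for every $i$, and the displacement caused by each proximal factor tends to zero.

Now argue by induction on $i$, assuming that $u^{i-1}_\sigma(t)\to u(t)$. If $T^i$ is proximal, we are done. If $T^i_\sigma=S^i_\sigma\circ P_i$, then $u^i_\sigma(t)\to P_iu(t)$, by (\ref{contraction}) and the continuity of the flow at time zero. Thus $d(P_iu(t),o)=d(u(t),o)$, and (\ref{strict}) forces $P_iu(t)=u(t)$. This proves the claim.

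Fix $v\in D(E)$. Let $\sigma_i:=\sigma$ for a proximal factor, and $\sigma_i:=\int_0^\sigma e^{\lambda_ir}dr$ for a flow factor. Sum (\ref{proxineq}) and (\ref{flowineq}) over all the steps between the times $t'$ and $t$. With $I_\sigma:=[\sigma\lfloor t'/\sigma\rfloor,\sigma\lfloor t/\sigma\rfloor]$, we get
\[
\frac12d^2(u_\sigma(t),v)-\frac12d^2(u_\sigma(t'),v)+\sum_{i=1}^m\frac{\sigma_i}\sigma\int_{I_\sigma}\Big[E_i(u^i_\sigma)+\frac{\lambda_i}2d^2(u^i_\sigma,v)-E_i(v)\Big]\le0.
\]
The integrands are uniformly bounded below by (\ref{growth}), and $\sigma_i/\sigma\to1$. Fatou's lemma and the lower semicontinuity of each $E_i$ now yield (\ref{EVI}), with $F=E$ and $\lambda=\sum_i\lambda_i$. In particular, $u(t)\in D(E)$ for almost every $t$, so $u$ takes its values in $\overline{D(E)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sumthm}]
Each $S^i$ is a flow factor, with $P$ the identity. Apply Theorem \ref{prodthm} and take $\sigma=t/n$.
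\end{proof}

\begin{proof}[Proof of Corollary \ref{wasscor}]
We check that $J^i$ is a proximal factor. This is the argument of \cite[Theorem 4.1.2]{AGS}, which we recall because the starting point may lie outside $\overline{D(E_i)}$. For small $\tau$ and any $\mu\in\cP_2(H)$, coercivity shows that $\Psi:=E_i+W_2^2(\mu,\cdot)/(2\tau)$ is bounded below. By hypothesis and \cite[Lemma 9.2.1]{AGS}, any $\nu_0,\nu_1\in D(E_i)$ are joined by a generalized geodesic with base $\mu$ on which
\[
\Psi(\nu_\theta)\le(1-\theta)\Psi(\nu_0)+\theta\Psi(\nu_1)-\frac{1+\lambda_i\tau}{2\tau}\theta(1-\theta)W_2^2(\nu_0,\nu_1).
\]
Taking $\theta=1/2$ shows that minimizing sequences are Cauchy, so $\Psi$ has a unique minimizer $J^i_\tau\mu$. Taking $\nu_0=J^i_\tau\mu$ and letting $\theta\to0$ gives (\ref{proxineq}) with $\gamma=1$. Now apply Theorem \ref{prodthm}.
\end{proof}

\section{Examples and Applications}

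\subsection{Condition (\ref{strict}) Cannot Be Dropped}\label{sharp}

On $X=\R$, let $E_1(x)=-x$ for $x\ge0$, let $E_2(x)=x$ for $x\le0$, and set both equal to $\infty$ elsewhere. Both functionals are convex and generate $0$-flows. The maps $P_1x=|x|$ and $P_2x=-|x|$ are $1$-Lipschitz retractions onto their domains, but they violate (\ref{strict}) at $v=0$. Since $D(E)=\{0\}$, the flow of the sum is constant. On the other hand, $S^2_\sigma P_2S^1_\sigma P_1x=-|x|-2\sigma$, so the product started at $0$ converges to $-2t$.

In this example, Proposition \ref{cauchy} still applies, and the trajectories do converge. What fails is the identification of the limit: the cycles close up without shrinking to a point.

\subsection{Diffusion with Constraints}\label{constraints}

On $\cP_2(\R^d)$, let $E_1$ be the entropy, whose flow is the heat flow. Let $\Omega$ be a closed convex set with nonempty interior, other than $\R^d$. Let $E_2$ vanish on measures supported in $\Omega$, and be infinite otherwise. The proximal map of $E_2$ is the push-forward $\pi_\#$ under the nearest point projection onto $\Omega$, and it is $1$-Lipschitz.

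A step of the heat flow puts mass outside $\Omega$, so that $E_2=\infty$. The projection then moves this mass to $\partial\Omega$, so that $E_1=\infty$. Thus the compatibility condition of \cite{CM} fails for either ordering of the functionals. Nevertheless, Theorem \ref{prodthm} gives
\[
\big(\pi_\#\circ S^1_{t/n}\big)^n\mu\longrightarrow S_t\mu\qquad\text{for every }\mu\in\cP_2(\Omega),
\]
where $S$ is the heat flow with Neumann boundary conditions. For the heat flow, this is the classical projection scheme for reflected Brownian motion. The same conclusion holds, with no further work, for the porous medium flow, and with any of the $\lambda$-convex potential or interaction energies of \cite[Section 9.3]{AGS} that have dense domain added as further factors.

One may also take for $E_2$ the indicator of the set of densities bounded by one. Corollary \ref{wasscor} then applies to the proximal maps. Han and Zhu \cite{HZ} recently proved that the projection onto this set is $1$-Lipschitz. Given their result, Theorem \ref{prodthm} also allows us to alternate the projection with the exact flow of $E_1$, as in the scheme of M\'esz\'aros and Santambrogio \cite{MeS} for crowd motion with diffusion.

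\subsection{Diffusion on Metric Measure Spaces}

Our last example concerns a space in which neither generalized geodesics nor compactness need be available. Let $(Z,d_Z,\mathfrak m)$ be an $\mathrm{RCD}(K,\infty)$ space with full support, not assumed to be locally compact. The relative entropy $\mathrm{Ent}_{\mathfrak m}$ has dense domain in $\cP_2(Z)$, and it generates a $K$-flow, the heat flow $H_t$ \cite{AGS2,AGMR}.

\begin{prop}
Let $V:Z\to\R\cup\{\infty\}$ have dense domain, be finite on a set of positive measure, and generate a $\kappa$-flow $\varphi_t$ on $Z$. Then $\mathrm{Ent}_{\mathfrak m}(\mu)+\int V\,d\mu$ generates a $(K+\kappa)$-flow $S$ on $\cP_2(Z)$. On the closure of its domain,
\[
S_t\mu=\lim_{n\to\infty}\big(H_{t/n}\circ(\varphi_{t/n})_\#\big)^n\mu.
\]
\end{prop}

\begin{proof}
By (\ref{growth}), $V$ has a quadratic lower bound, so $\mathcal V(\mu):=\int V\,d\mu$ is lower semicontinuous on $\cP_2(Z)$. Its domain contains the finitely supported measures on $D(V)$, and is therefore dense. The semigroup $(\varphi_t)_\#$ has continuous orbits, by dominated convergence. Integrating (\ref{flowineq}) for $V$ against an optimal plan gives (\ref{flowineq}) for $\mathcal V$. Hence $\mathcal V$ generates a $\kappa$-flow.

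Finally, there is a bounded set of positive measure on which $V$ is bounded. The normalized restriction of $\mathfrak m$ to this set shows that the sum is proper, and Theorem \ref{sumthm} applies.
\end{proof}

Thus the splitting of the Langevin dynamics into drift and diffusion converges on every such space, even for potentials that are neither continuous nor locally bounded.

\end{document}
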